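\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\bb}{\mathsf b}
\newcommand{\ww}{\mathsf w}
\newcommand{\vv}{\mathsf v}
\newcommand{\ff}{\mathsf f}
\newcommand{\ri}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Pearcey universality at frozen and gaseous cusps of periodic dimer models}
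\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the dimer model on a general doubly periodic bipartite planar graph, with arbitrary periodic weights and arbitrary boundary conditions. We prove that the Pearcey process governs the fluctuations at an ordinary cusp of the limit shape, whether the facet inside the cusp is frozen or gaseous. We need one geometric condition, on the place where the axis of the cusp leaves the facet. It holds automatically for the usual gas bubbles with four cusps. The proof uses neither a solvable comparison model nor a rigidity estimate. Positivity of the measure bounds the inverse Kasteleyn matrix in some gauge. From this bound we derive a double contour integral formula, and we identify its integrand by an improvement of flatness.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

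A random perfect matching of a large piece of a periodic bipartite planar graph defines a random surface. Lozenge and domino tilings are the simplest examples. The surface concentrates around a limit shape, which solves a variational problem \cite{CKP,KOS} and can be parametrized by the spectral curve of the model \cite{KO}. The limit shape has curved \emph{liquid} regions and flat \emph{facets}, separated by the arctic curve. For uniform lozenge tilings every facet is frozen. For general weights there are also \emph{gaseous} facets, in which the matching is random and correlations decay exponentially.

\subsection*{Cusp statistics and the universality conjecture}
Astala, Duse, Prause and Zhong \cite{ADPZ} showed that arctic curves have the same local geometry in all these models, with ordinary cusps and tacnodes as the only singularities. The fluctuations are conjectured to be universal as well. At a cusp the expected limit is the Pearcey process \cite{BH,TW,OR}.

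For general domains, results of this kind concern uniform lozenge tilings. Bulk, tangency and Airy statistics were treated in \cite{Agg}, \cite{AG} and \cite{AH}. The work closest to ours, and our starting point, is that of Huang, Yang and Zhang \cite{HYZ}. They proved Pearcey universality for simply connected polygons satisfying a genericity assumption, by coupling the tiling with non-intersecting Bernoulli walks. Recently Huang \cite{Hua} built an approximation of the inverse Kasteleyn matrix, valid also at cusps, for simply connected lozenge polygons with cyclically ordered sides and connected liquid region.

For other weights, the known results rest on exact formulas for special domains. Duits and Kuijlaars \cite{DK} found the Pearcey kernel at the gaseous cusps of the two-periodic Aztec diamond. Airy statistics in that model were obtained in \cite{BCJ,CDF}, and larger solvable families are studied in \cite{BB,BBG}. Here we treat all periodic models in general domains.

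\begin{thm}
Consider a periodic bipartite dimer model on a sequence of planar domains whose height functions converge to a limit shape. At every ordinary cusp satisfying Assumption \ref{ass}, frozen or gaseous, the rescaled height fluctuations converge to the Pearcey process.
\end{thm}

The precise statements are Theorem \ref{thm:main} and Corollary \ref{cor}. The domains need not be polygonal or simply connected, no rate of convergence is assumed, and away from the axis of the cusp the graph and its weights are arbitrary.

\subsection*{Proof ideas}
The scheme of \cite{HYZ} needs paths with a local Gibbs property, a solvable model to compare with, and optimal rigidity. None of these is available here. We work directly with the inverse Kasteleyn matrix $\cG$, in four steps.

First, a theorem of Rump \cite{Rum} on real matrices implies that $|\cG(\bb,\ww)|\le Ce^{\phi(\bb)-\phi(\ww)}$ for some function $\phi$. We find $\phi$ to leading order by cutting the graph along a slit and applying the variational principle. In the liquid region its limit is the function dual to the limit shape that appears in \cite{BoB}.

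Second, a discrete Cauchy formula turns these bounds into a double contour integral for $\cG$. Its integrand is that of the Pearcey kernel, times an unknown holomorphic factor $E(\zeta,\eta)$ of size $e^{o(n)}$.

Third, products of entries of $\cG$ around a cycle are bounded, since $\phi$ cancels from them. This forces $\log|E|$ to be nearly of the form $\Re(g(\zeta)-g(\eta))$, and such a term can be absorbed by moving the cusp. Iterating on shrinking scales makes $E$ polynomially bounded. The iteration is modelled on improvement of flatness in elliptic regularity theory; see e.g.\ \cite{Sav}.

Finally, every limit of $E$ on the Pearcey scale is a polynomial. We show that a non-constant polynomial would give some linear statistic a negative variance.

We do not treat tacnodes or cuspidal turning points. For exact dilations of a polygon, we also leave open whether the centering in Theorem \ref{thm:main} can be taken exactly at the cusp of the limit shape, as it is in \cite{HYZ}.

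\subsection*{Organization of the remaining text}
Section \ref{s:setup} states the results and Section \ref{s:tools} gives two basic tools. Section \ref{s:proof} deduces the results from three propositions. The first is proved in Sections \ref{s:gauge} and \ref{s:formula}, the second in Section \ref{s:flat}, and the third in Section \ref{s:rigid}.

\section{Setup and main results}\label{s:setup}

The letters $C,c$ denote positive constants that do not depend on $n$ and may change between occurrences. A holomorphic function is \emph{real} if it commutes with complex conjugation. We write $\one_e$ for the indicator that the edge $e$ is in the matching.

\subsection{Periodic dimer models}
Let $\GG$ be a connected, locally finite, $\Z^2$-periodic bipartite plane graph with positive periodic edge weights. We assume that every edge lies in some periodic perfect matching. Black and white vertices are denoted by $\bb$ and $\ww$. When a vertex or a face is used as a vector, it stands for the label in $\Z^2$ of its fundamental domain.

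Let $K(\ww,\bb)$ be a real periodic Kasteleyn matrix. For $\ww,\bb$ in one fundamental domain put
\[
\widehat K(z_1,z_2)_{\ww\bb}=\sum_{v\in\Z^2}K(\ww,\bb+v)z_1^{v_1}z_2^{v_2},\qquad P=\det\widehat K .
\]
We assume that the Newton polygon $\cN$ of $P$ has non-empty interior. For $B\in\R^2$ let $\mathbb T_B$ be the torus $|z_j|=e^{B_j}$. The Ronkin function $\cR(B)$ is the mean of $\log|P|$ on $\mathbb T_B$. Its Legendre transform $\sigma$ is the surface tension, a continuous convex function on $\cN$. The amoeba is the set of $B$ such that $P$ has a zero on $\mathbb T_B$. We call the components of its complement \emph{holes}.

The curve $P=0$ is a Harnack curve, which has the following consequences \cite{KOS,Mik}. Each hole $O$ is convex, and $\partial O$ is analytic with non-vanishing curvature. For $B\in\partial O$ the torus $\mathbb T_B$ meets the curve in exactly one point, which is real and smooth. The gradient $\nabla\cR$ is continuous, and constant on each hole. The subdifferential $\partial\sigma(\nabla\cR(B))$ equals $\overline O$ for $B\in O$, and equals $\{B\}$ for $B$ in the interior of the amoeba.

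\subsection{Limit shapes}
View a matching as a unit flow from white to black vertices, and subtract a fixed periodic flow with the same divergence and mean zero. The \emph{height function} $H$ is defined on faces. Its increment along a dual path is the flux of this difference from left to right. The \emph{tilt} of a Lipschitz function $h$ is $m=(\partial_2h,-\partial_1h)$.

\begin{lem}[Variational principle \cite{CKP,KOS,Kuc}]\label{lem:vp}
Let $\Lambda$ be a simply connected polygon. Every function on $\Lambda$ with tilt in $\cN$ is a uniform limit of rescaled height functions $n^{-1}H(n\,\cdot)$. Suppose that boundary heights on $n\Lambda$ admit a matching and converge uniformly after rescaling. Then the partition function is $\exp(-n^2\min\int_\Lambda\sigma(m)+o(n^2))$, and the rescaled height function converges in probability to the minimizer.
\end{lem}

Our setting is local. Let $U\subset\R^2$ be bounded, open and simply connected. Let $\GG_n$ be finite weighted bipartite plane graphs that have perfect matchings and agree with $\GG$ in $nU$. Sample a matching of $\GG_n$ with probability proportional to its weight. We assume that $n^{-1}H(n\,\cdot)$ converges in probability, locally uniformly in $U$, to a deterministic function $h$ with tilt $m$. By Lemma \ref{lem:vp}, $h$ minimizes $\int\sigma(m)$ on every rectangle in $U$.

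Choose a real Kasteleyn matrix of $\GG_n$ that agrees with $K$ in $nU$, and denote its inverse by $\cG$. The occupied edges $e=\ww_e\bb_e$ in $nU$ form a determinantal process \cite{Ken} with kernel
\begin{equation}\label{eq:T}
T(e,e')=K(\ww_e,\bb_e)\,\cG(\bb_e,\ww_{e'}).
\end{equation}

\subsection{Cusps}
A \emph{facet} is a region where $m=\nabla\cR(O)$ for a hole $O$. It is gaseous if $O$ is bounded and frozen otherwise. We describe the arctic curve through the Kenyon--Okounkov parametrization \cite{KO,ADPZ}.

\begin{definition}\label{def:reg}
Let $O$ be a hole and $m_0=\nabla\cR(O)$. Let $L(\zeta)$ be a regular analytic parametrization of an arc of $\partial O$, continued to small complex $\zeta$. A point $p$ is \emph{regular of order $k\in\{2,3\}$} if, for some such $L$ and some real holomorphic $S$, the function
\[
S_X(\zeta)=S(\zeta)+X\cdot L(\zeta)
\]
has the following properties. First, $S_p'$ has a zero of order exactly $k$ at $0$. Second, for $X$ near $p$ we have $m(X)=\nabla\cR(\Re L(\zeta(X)))$ if $S_X'$ has a non-real zero $\zeta(X)$ near $0$, and $m(X)=m_0$ otherwise. We put $B(p)=L(0)$. Points of order $2$ are \emph{smooth points} of the arctic curve, and points of order $3$ are \emph{ordinary cusps}.
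\end{definition}

Fix an ordinary cusp and place it at the origin. After a gauge transformation, the point of the spectral curve over $B(0)$ is $(1,1)$, so $B(0)=0$. In a suitable positively oriented basis $e_1,e_2$ of $\Z^2$ we can then take
\[
L(\zeta)=(-\zeta,\varpi(\zeta)),\qquad \varpi''(0)>0,\qquad S(\zeta)=-\kappa\zeta^4/4+O(\zeta^5).
\]
Exchanging the two colours and reversing the basis changes the sign of $S$, so we assume $\kappa>0$. For small real $a$, the \emph{$a$-coordinates} of $X\in\R^2$ are
\[
t=\varpi''(a)X_2,\qquad x=X_1-\varpi'(a)X_2 .
\]
They satisfy $X\cdot(L(a+\zeta)-L(a))=t\ell_a(\zeta)-x\zeta$, where $\ell_a(\zeta)=\zeta^2/2+O(\zeta^3)$. In $0$-coordinates the facet near the cusp is approximately $|x|<2(t/3)^{3/2}$. We call the ray $\{x=0,\ t>0\}$ the \emph{axis}.

\begin{assumption}\label{ass}
There is a point $q$ on the axis such that $[0,q]\subset U$, the tilt equals $m_0$ near each point of the open segment $(0,q)$, and one of the following holds.
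\begin{enumerate}
\item[(a)] \emph{The axis meets the liquid region.} The point $q$ is regular and $B(q)\ne B(0)$.
\item[(b)] \emph{The axis meets another frozen facet.} Near $q$, a line through $q$ separates our facet from a facet of tilt $m_1\neq m_0$, where $m_0$ and $m_1$ lie on a common side of $\cN$.
\item[(c)] \emph{The axis meets a wall.} In this case $\GG_n$ agrees with $\GG$ in $nU$ only up to a dual path, and the edges crossing this path are absent. The vertices of $\GG_n$ that lose an edge in this way all have the same colour. The rescaled path converges to a segment, or two segments joined at $q$, crossing the axis transversally at $q$. The heights converge uniformly up to the path, and $m=m_0$ near $q$.
\end{enumerate}
\end{assumption}

Suppose that the boundary of a gas bubble consists of regular points and covers $\partial O$ once, as for the usual bubble with four cusps. Then (a) holds at each of its cusps. Case (c) describes the sides of lozenge polygons and of Aztec diamonds. Some condition of this kind is to be expected: a single path entering the cusp along its axis is invisible in $h$, yet it changes the limit to the Pearcey process with inliers \cite{ADMV}.

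\subsection{Pearcey process}
For $X=(t,x)$ put $\Sigma_X(z)=-z^4/4+tz^2/2-xz$. Let $\Gamma$ be the imaginary axis, oriented upwards. Let $\Gamma'$ consist of four rays, running from $\pm e^{\pi\ri/4}\infty$ to $0$ and from $0$ to $\pm e^{-\pi\ri/4}\infty$. For a polynomial $Q$ define
\begin{equation}\label{eq:DQ}
D_Q(X,X')=\frac1{(2\pi\ri)^2}\int_\Gamma\int_{\Gamma'}e^{\Sigma_X(z)-\Sigma_{X'}(w)}\frac{Q(z,w)}{z-w}\,\rd w\,\rd z .
\end{equation}
Let $\mathfrak p(t,x)=\one_{t>0}(2\pi t)^{-1/2}e^{-x^2/2t}$. The Pearcey process $\mathcal P(t)\subset\R$ is the determinantal process with extended kernel $D_1(X,X')-\mathfrak p(X-X')$ \cite{TW,OR}.

\subsection{Main results}
Let $G_B(\bb,\ww)$ be the mean of $(\widehat K^{-1})_{\bb\ww}\,z_1^{(\bb-\ww)_1}z_2^{(\bb-\ww)_2}$ over $\mathbb T_B$. This is a two-sided inverse of $K$. It is the same for all $B\in O$, and we denote this Green function of the facet by $G$. On the curve $(z_1,z_2)=e^{L(\zeta)}$ the adjugate of $\widehat K$ has rank one, so we can write
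\[
-\frac{(\operatorname{adj}\widehat K)_{\bb\ww}}{z_2\,\partial_{z_2}P}=\chi_\bb(\zeta)\chi^*_\ww(\zeta),
\]
with $\chi,\chi^*$ real holomorphic in $\zeta$ and periodic in the vertex. For a matrix $M$ we write $M^a(\bb,\ww)=e^{-(\bb-\ww)\cdot L(a)}M(\bb,\ww)$, which is a change of gauge.

\begin{thm}\label{thm:main}
Suppose Assumption \ref{ass} holds, and let $\varrho=(\kappa n)^{-1/4}$. There are deterministic points $Y_n=o(n)$ and numbers $a_n\to0$ with the following property. For $\vv\in\Z^2$ let $(t,x)$ be the $a_n$-coordinates of $\vv-Y_n$, and put $X_\vv=(\varrho^2t,\varrho x)$. Then
\[
\cG^{a_n}(\bb,\ww)=G^{a_n}(\bb,\ww)+\varrho\,\chi_\bb(0)\chi^*_\ww(0)\,D_1(X_\bb,X_\ww)+o(\varrho),
\]
uniformly for $X_\bb,X_\ww$ in bounded sets.
\end{thm}

The Gaussian part of the Pearcey kernel comes from $G$; see Lemma \ref{lem:green}(iii). In a gaseous facet the heights have local fluctuations of order one. As in \cite{BCJ}, these are removed by averaging. Fix a face $\ff$.

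\begin{cor}\label{cor}
For every continuous compactly supported $g:\R^2\to\R$,
\[
\varpi''(0)\varrho^2\sum_{v\in\Z^2}g(X_v)\big[H(\ff+v+e_1)-H(\ff+v)-\partial_1h(0)\big]\longrightarrow\int\sum_{x\in\mathcal P(t)}g(t,x)\,\rd t
\]
in distribution and in all moments.
\end{cor}

\begin{rem}
For lozenge tilings, $\widehat K=1-z_2^{-1}(1-\beta+\beta z_1^{-1})$ with $0<\beta<1$. Then $\chi\chi^*=-1$, the restriction of $G$ to a row is the identity, and the Bernoulli paths have kernel $I-\cG$. So Theorem \ref{thm:main} gives convergence of the paths as point processes at finitely many times, the mode of convergence used in \cite{HYZ}. The corrections $Y_n$ and $a_n$ are needed in our setting, because moving the boundary by $o(n)$ shifts and turns the cusp without changing $h$.
\end{rem}

In the rest of the paper we replace $n$ by $\kappa n$, so that $\kappa=1$.

\section{Gauge bound and Green functions}\label{s:tools}

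The first lemma is our only a priori information on $\cG$. It follows from Rump's cycle bound for the sign-real spectral radius \cite{Rum}. We include a proof along his lines.

\begin{lem}\label{lem:gauge}
There is a real function $\phi=\phi_n$ on the vertices of $\GG_n$ in $nU$ such that
\[
|\cG(\bb,\ww)|\le Ce^{\phi(\bb)-\phi(\ww)}\quad\text{for all }\bb,\ww,\qquad \phi(\bb)\le\phi(\ww)\quad\text{for adjacent }\bb,\ww .
\]
\end{lem}

\begin{proof}
Let $\lambda$ be the largest geometric mean of $|T|$ along a cycle of indices. For positive $\lambda'\ge\lambda$, the weights $\log(|T|/\lambda')$ have no positive cycle. Longest paths then give a function $\phi$ on edges with $|T(e,e')|\le\lambda'e^{\phi(e)-\phi(e')}$. Let $\phi(\bb)$ be its minimum over the edges at $\bb$, and $\phi(\ww)$ its maximum over the edges at $\ww$. It therefore suffices to show that $\lambda\le6$.

Suppose $\lambda>6$. Conjugate $T$ so that $|T|\le\lambda$, and restrict it to an optimal simple cycle $1\to\dots\to k\to1$. Then $|T_{i,i+1}|=|T_{k1}|=\lambda$. Choose $x_j=\pm3^{-j}$ successively, so that $T_{i,i+1}x_{i+1}$ has the sign of $\sum_{j\le i}T_{ij}x_j$. For $i<k$ we get $|(Tx)_i|\ge\lambda3^{-i-1}/2$, and also $|(Tx)_k|\ge\lambda/6$. Hence $d_i=-x_i/(Tx)_i$ satisfies $|d_i|\le6/\lambda<1$. The matrix $I+\operatorname{diag}(d)T$ annihilates $x$. But its determinant is $\mathbb E\prod_i(1+d_i\one_{e_i})>0$, a contradiction.
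\end{proof}

Define the plane waves $\psi_\bb(\zeta)=\chi_\bb(\zeta)e^{\bb\cdot L(\zeta)}$ and $\psi^*_\ww(\zeta)=\chi^*_\ww(\zeta)e^{-\ww\cdot L(\zeta)}$. They satisfy $K\psi=0$ and $\psi^*K=0$. For an oriented dual path $\gamma$, let $K_\gamma(\ww,\bb)$ be $K(\ww,\bb)$ times the signed number of crossings of the edge by $\gamma$. A crossing is positive when $\bb$ is on the left. If $\gamma$ is closed and $W$ denotes multiplication by its winding number, then
\begin{equation}\label{eq:comm}
K_\gamma=KW-WK .
\end{equation}
Write $G_\zeta=G_{\Re L(\zeta)}$. Since $1/|P|$ has bounded integral over $\mathbb T_B$ for $B$ near $0$, we have there
\begin{equation}\label{eq:GB}
|G_B(\bb,\ww)|\le Ce^{B\cdot(\bb-\ww)} .
\end{equation}

\begin{lem}\label{lem:green}
The following hold for small $\zeta$ and small real $a$.
\begin{enumerate}
\item[(i)] If $\Im\zeta\ge0$, then $G_\zeta(\bb,\ww)-G(\bb,\ww)=\frac1{2\pi\ri}\int_{\bar\zeta}^\zeta\psi_\bb(\xi)\psi^*_\ww(\xi)\,\rd\xi$.
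\item[(ii)] If $\gamma$ runs from a face $\ff$ to $\ff+e_1$, then $\psi^*(\zeta)K_\gamma\psi(\zeta)=-1$.
\item[(iii)] Let $(t,x)$ be the $a$-coordinates of $\bb-\ww$. Then $|G^a(\bb,\ww)|\le C(1+|t|)^{-1/2}$. If $a,\varrho\to0$ and $(\varrho^2t,\varrho x)\to(t_0,x_0)$ with $t_0\ne0$, then
\[
\varrho^{-1}G^a(\bb,\ww)=-\chi_\bb(0)\chi_\ww^*(0)\,\mathfrak p(t_0,x_0)+o(1).
\]
\item[(iv)] For some $B\in O$ we have $|G(\bb,\ww)|\le Ce^{B\cdot(\bb-\ww)-c|\bb-\ww|}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), increase $B_2$ from $\Re\varpi(\zeta)$ until $B$ enters $O$. The $z_2$-contour crosses the simple pole $e^{\varpi(\xi)}$ exactly when $z_1=e^{-\xi}$ with $\xi\in[\bar\zeta,\zeta]$. The residues give the formula.

In (ii), the left side is the flux of a periodic divergence-free flow through one period. It equals $\chi^*(z_2\partial_{z_2}\widehat K)\chi$, which is $-1$ by Jacobi's formula for $\partial_{z_2}P$.

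For (iii) fix a small $\delta>0$. If $t\le0$, then \eqref{eq:GB} with $B=L(a)+(0,\delta)$ gives $|G^a|\le Ce^{ct}$. If $t>0$, then (i) and \eqref{eq:GB} at $\zeta=a+\ri\delta$ give
\[
G^a(\bb,\ww)=-\frac1{2\pi}\int_{-\delta}^\delta(\chi_\bb\chi^*_\ww)(a+\ri y)\,e^{t\ell_a(\ri y)-\ri xy}\,\rd y+O(e^{-ct}).
\]
Both claims follow, since $\Re\ell_a(\ri y)\le-y^2/4$. Finally, (iv) is \eqref{eq:GB} optimized over a small disc in $O$.
\end{proof}

By (ii), some edge has $\chi_\bb(0)\chi_\ww^*(0)\ne0$. We fix one and call its translates \emph{marked edges}.

\section{Dimer cusp universality: proof of Theorem \ref{thm:main}}\label{s:proof}

We state three propositions and deduce the main results from them.

\subsection*{Basic setup}
A \emph{chart} is a quadruple $(Y,a,r,N)$, where $Y\in\R^2$, $a$ is real and small, $r>0$ is small, and $N\ge1$. If $\vv-Y$ has $a$-coordinates $(t,x)$, the \emph{chart coordinates} of $\vv$ are $(t_\vv,x_\vv)=(r^2t/N,\ rx/N)$. The \emph{box} of the chart is the set $|t_\vv|,|x_\vv|\le1/100$. Put
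\[
\widetilde\Sigma_\vv(\zeta)=-\zeta^4/4+t_\vv r^{-2}\ell_a(r\zeta)-x_\vv\zeta .
\]
On bounded sets this differs from $\Sigma_{(t_\vv,x_\vv)}$ by $O(r)$. Let $\Gamma_1,\Gamma_1'$ be the parts of $\Gamma,\Gamma'$ in the unit disc.

\begin{definition}
The chart is \emph{$\lambda$-flat} if $\GG_n$ agrees with $\GG$ on its box, this box lies in $nU$, and there is a real holomorphic function $E$ on $|\zeta|,|\eta|<2$ such that $E(\zeta,\zeta)=1$, $|E|\le e^\lambda$, and for all $\bb,\ww$ in the box
\begin{equation}\label{eq:flat}
\Big|(\cG^a-G^a)(\bb,\ww)-\frac r{(2\pi\ri)^2}\int_{\Gamma_1}\!\int_{\Gamma_1'}\chi_\bb\chi_\ww^*\,e^{N(\widetilde\Sigma_\bb(\zeta)-\widetilde\Sigma_\ww(\eta))}\frac{E(\zeta,\eta)}{\zeta-\eta}\,\rd\eta\,\rd\zeta\Big|\le e^{-N/100}.
\end{equation}
Here $\chi_\bb=\chi_\bb(a+r\zeta)$ and $\chi^*_\ww=\chi^*_\ww(a+r\eta)$.
\end{definition}

\subsection{Three ingredients}

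\begin{prop}\label{prop:start}
Let $\e>0$. For every small enough $r>0$ and all large $n$, the chart $(0,0,r,N)$ with $N=nr^4$ is $\e N$-flat.
\end{prop}

\begin{prop}\label{prop:improve}
There are $\theta,\e_0\in(0,1/2)$ with the following property. Suppose that $(Y,a,r,N)$ is $\e N$-flat, that $\e,r,|a|\le\e_0$, and that $\e N\ge\e_0^{-1}\log(N/r)$. Then there is a $\theta^{1/2}\e N'$-flat chart $(Y',a',\theta r,N')$. Moreover $a'=a+O(\e r)$, $N'=\theta^4N(1+O(\e))$, and the coordinates of $Y'$ in the first chart are $O(\e)$.
\end{prop}

We abbreviate $D_Q((0,y),(0,x))$ to $D_Q(y,x)$.

\begin{prop}\label{prop:rigid}
Let $\delta\in\{0,1\}$, and let $Q$ be a real polynomial with $Q(z,z)\equiv\delta$. Suppose that for all real $g\in C_c(\R)$,
\begin{equation}\label{eq:var}
\iint g(x)g(y)D_Q(x,y)D_Q(y,x)\,\rd x\,\rd y\le\delta\int g(x)^2D_Q(x,x)\,\rd x .
\end{equation}
Then $Q\equiv\delta$.
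\end{prop}

\subsection{The Pearcey limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Start from Proposition \ref{prop:start} with small $\e$ and $r$, and apply Proposition \ref{prop:improve} repeatedly. The $k$-th chart is $\e_kN_k$-flat, with
\[
r_k=\theta^kr,\quad\e_k=\theta^{k/2}\e,\quad N_k=nr_k^4(1+O(\e)),\quad a_k=O(\e),\quad Y_k=O(\e n).
\]
Stop at the first $k$ with $\e_kN_k<\e_0^{-1}\log(N_k/r_k)$. Since $\e_kN_k$ has order $nr_k^{9/2}$, at this step $r_k=n^{-2/9+o(1)}$ and $N_k=n^{1/9+o(1)}$. In particular $N_k/r_k\le N_k^4$. Now let the initial $\e$ and $r$ tend to zero slowly enough. We obtain charts $(Y_n,a_n,r,N)$ satisfying \eqref{eq:flat}, with
\[
Y_n=o(n),\quad a_n\to0,\quad N=n^{1/9+o(1)},\quad rN^{-1/4}=(1+o(1))\varrho,\quad|E|\le N^C .
\]

Put $Q_n(z,w)=E(N^{-1/4}z,N^{-1/4}w)$, and let $M_n\ge1$ be the maximum of $|Q_n|$ on the unit bidisc. By the three circles theorem, $|Q_n|\le M_nR^{4C}$ on the bidisc of radius $R\in[1,N^{1/4}]$. So every subsequence has a further subsequence of one of two kinds.
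\begin{itemize}
\item $Q_n$ converges to a polynomial $Q$ with $Q(z,z)=1$. Put $\delta=1$ and $M_n'=1$.
\item $M_n\to\infty$, and $Q_n/M_n$ converges to a polynomial $Q\neq0$ with $Q(z,z)=0$. Put $\delta=0$ and $M_n'=M_n$.
\end{itemize}
In both cases, dominated convergence in \eqref{eq:flat} gives, uniformly on bounded sets,
\begin{equation}\label{eq:sub}
(\cG^{a_n}-G^{a_n})(\bb,\ww)=\varrho M_n'\big(\chi_\bb(0)\chi^*_\ww(0)D_Q(X_\bb,X_\ww)+o(1)\big).
\end{equation}

Let $g\in C_c(\R^2)$, and put $g_e=\varrho^2g(X_{\bb_e})$ for marked edges $e$. Then
\[
0\le\operatorname{Var}\sum_eg_e\one_e=\sum_eg_e^2T(e,e)-\sum_{e,e'}g_eg_{e'}T(e,e')T(e',e).
\]
There are of order $\varrho^{-3}$ marked edges per unit of rescaled area, so the first sum is $O(\varrho)$. In the second sum write $\cG=G+(\cG-G)$. The term with two factors $G$ is $O(\varrho)$ by Lemma \ref{lem:green}(iv). The other terms are Riemann sums. By Lemma \ref{lem:green}(iii) their singularity is at worst $(\varrho^2+|t-t'|)^{-1/2}$, which is uniformly integrable. Dividing by $(M_n')^2$ and using \eqref{eq:sub}, we get
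\[
\iint g(X)g(X')\big[2\delta\,\mathfrak p(X-X')-D_Q(X,X')\big]D_Q(X',X)\,\rd X\,\rd X'\ge0 .
\]
Letting $g$ concentrate on the line $t=0$ gives \eqref{eq:var}. Hence $Q\equiv\delta$ by Proposition \ref{prop:rigid}. This excludes the second kind of subsequence. For the first kind, \eqref{eq:sub} is the assertion of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The left side has the form $\sum_eg_e(\one_e-K(\ww_e,\bb_e)G(\bb_e,\ww_e))$ with $g_e=O(\varrho^2)$. The $k$-th cumulant of $\sum g_e\one_e$ is $(-1)^{k-1}(k-1)!\operatorname{tr}(gT)^k$, plus a linear combination of traces $\operatorname{tr}(g^{j_1}T\cdots g^{j_l}T)$ with $l<k$ and $\sum j_i=k$.

Expand each $\cG$ as $G+(\cG-G)$. For $k=1$ the term containing only $G$ is cancelled by the centering. For $k\ge2$ such terms are $O(\varrho^{2k-3})$, by Lemma \ref{lem:green}(iv). Every other term is $\varrho^{2(k-l)}$ times a Riemann sum. These sums converge, because the factors $G$ form open chains and each has an integrable singularity. Summing over the edges crossed between $\ff+v$ and $\ff+v+e_1$ gives the factor $-\psi^*(0)K_\gamma\psi(0)=1$ at each index.

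So the cumulants converge to those given by the kernel $D_1-\mathfrak p$; note that cyclic products of $\mathfrak p$ vanish. The limit has exponential moments, as does the number of points of $\mathcal P(t)$ in a compact set, locally uniformly in $t$. Hence its moments determine its law.
\end{proof}

\section{Macroscopic limit of the gauge}\label{s:gauge}

In case (c) of Assumption \ref{ass} we call the vertices of $\GG$ beyond the wall \emph{missing}, and extend $h$ affinely. On missing vertices we put $\cG=0$. We also put $\phi=+\infty$ there if the vertices that lose an edge are black, and $\phi=-\infty$ if they are white. In both cases $\phi(\bb)\le\phi(\ww)$ still holds on every edge of $\GG$ in $nU$.

\subsection{Two comparison lemmas}
A direction $\tau$ is \emph{admissible} at $m\in\cN$ if $m-\mu\tau$ is interior to $\cN$ for small $\mu>0$. If $\tau$ is a unit vector and $y$ is the signed distance to the right of a line with direction $\tau$, then $h+\mu y$ has tilt $m-\mu\tau$. In the next two lemmas, $\vv$ and $\vv'$ are any vertices with $\vv/n\to X$ and $\vv'/n\to X'$.

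\begin{lem}\label{lem:lip}
Let $(s,y)$ be bi-Lipschitz piecewise affine coordinates on an open set $V\subset U$, with $y$ increasing to the right of the direction of increasing $s$. Suppose that the tilt of $h+y$ on $V$ lies in a compact subset of the interior of $\cN$. Let $X,X'$ be joined in $V$ by a level line of $y$, with $l=s(X')-s(X)>0$. Then $\phi(\vv')\ge\phi(\vv)-Cnl$ for large $n$. The constant depends only on the model, the compact set and the bi-Lipschitz constant.
\end{lem}

\begin{proof}
By subdividing, we may assume that $X=(0,0)$, $X'=(l,0)$, and that $V$ contains $R=[-l,2l]\times[-\vartheta l,\vartheta l]$. Here $\vartheta$ is a small constant chosen below.

Every edge lies in a periodic matching, so there is a strictly positive periodic fractional matching. Write $h+y$ as a convex combination of its affine limiting height and a function with tilt in $\cN$. Approximate the latter by a matching, using Lemma \ref{lem:vp}. This gives a fractional matching $\omega$ on $nR$ with all $\omega_e\ge\omega_0>0$ and with rescaled height $h+y+o(1)$.

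Take a real level $\lambda$ with $\phi(\vv')<\lambda<\phi(\vv)$. Each edge leaving $\{\phi>\lambda\}$ has its white end in this set. Orient the dual edges so that the white end is on the left. In $nR$ they decompose into simple loops and simple arcs ending on the boundary. One of these, say $\gamma$, has $\vv$ on its left and $\vv'$ on its right. All edges crossed by $\gamma$ have the same orientation, so comparing heights gives
\[
\sum_{e\in\gamma}\mathbb P(\one_e=1)=\sum_{e\in\gamma}\omega_e-n\Delta y+o(n),
\]
where $\Delta y$ is the increment of $y$ along $\gamma/n$. For a loop the last two terms are absent.

We claim that the left side is at least $\omega_0|\gamma|/2$. This is clear for a loop. An arc passes near the segment $[X,X']$, so $|\gamma|\ge c\vartheta nl$ and the term $o(n)$ is negligible. If $s$ varies by more than $l/2$ on the arc, then $|\gamma|\ge cnl$, and we choose $\vartheta$ so that $n|\Delta y|\le\omega_0|\gamma|/4$. Otherwise both ends lie on the sides $y=\pm\vartheta l$. The arc then cannot run from $y=-\vartheta l$ to $y=\vartheta l$, because it would have $\vv$ on its right or $\vv'$ on its left. So $\Delta y\le o(1)$, and the claim follows.

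Thus $\gamma$ crosses at least $c|\gamma|$ edges that have probability at least $\omega_0/4$. By \eqref{eq:T} and Lemma \ref{lem:gauge}, such an edge has $\phi(\ww)-\phi(\bb)\le C$. It therefore serves a set of levels of measure at most $C$. Also, $\gamma$ lies within distance $C\min(|\gamma|,nl)$ of $\{\vv,\vv'\}$. Hence the levels with $\min(|\gamma|,nl)\in[2^j,2^{j+1})$ have measure at most $C4^j/2^j$. Summing over $j$ proves the lemma.
\end{proof}

\begin{lem}\label{lem:slit}
Let $[X,X']\subset U$ be a segment with unit direction $\tau$, near which $\GG_n$ agrees with $\GG$. Suppose that $m$ is continuous and liquid near the segment, or that the segment lies inside a facet at whose tilt $\tau$ is admissible. Then
\[
\liminf_{n\to\infty}\frac{\phi(\vv')-\phi(\vv)}n\ge\int_{[X,X']}\ \inf_{B\in\partial\sigma(m)}B\cdot\tau\ \rd s .
\]
\end{lem}

\begin{proof}
Normalize $\phi(\vv)=0$. By Lemma \ref{lem:lip} we may pass to a subsequence on which $\phi(\vv')/n$ has a finite limit. By the same lemma and Helly's theorem, we may also assume that $\phi/n$ converges along the open segment to a function $\Phi(s)$, with $\Phi(s)+Cs$ increasing. The convergence is locally bounded, and it holds along any sequence of vertices approaching a continuity point of $\Phi$. The increment of $\Phi$ over the segment is at most $\lim\phi(\vv')/n$. So it suffices to bound $\int g\,\rd\Phi$ from below, for smooth $g\ge0$ supported inside the segment.

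\emph{A configuration with a jump.} Let $\Lambda$ be a thin rectangle to the right of the segment, having it as one side, and let $y$ be the distance to this side. Bound $n\Lambda$ by a simple dual loop, and call the part of the loop along the segment the \emph{slit}. Take $0<\delta\ll\e\ll\mu\ll1$. The function $\hat h=h+\mu y-\e g(s)+\delta$ has tilt in $\cN$. Let $\hat H$ be a height function on $n\Lambda$ approximating it, with $\hat H-H$ integer valued.

There are $e^{O(n)}$ possible states of the edges crossing the loop. Fix one that has probability $e^{-O(n)}$ and is realized by a height function $H$ whose rescaling is $o(1)$-close to $h$. Then $H'=\min(H,\hat H)$ is a height function on $n\Lambda$. It agrees with $H$ on the loop, except along the slit.

Let $I$ and $I'$ be the sets of slit edges occupied in $H$ and in $H'$. Delete from $\GG_n$ all slit edges, the left ends of the edges in $I$, and the right ends of the edges in $I'$. Let $Z'$ be the partition function of the new graph and $Z$ that of $\GG_n$. Combine configurations outside the loop having the boundary values of $H$ with configurations inside having those of $H'$. Since $h$ is a minimizer, Lemma \ref{lem:vp} gives
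\begin{equation}\label{eq:low}
\liminf n^{-2}\log(Z'/Z)\ge-\int_\Lambda\big(\sigma(m')-\sigma(m)\big),
\end{equation}
where $m'$ is the tilt of $\min(h,\hat h)$.

\emph{An upper bound.} A cycle of the new graph encloses all of the deleted vertices or none, and their number is even. So the Kasteleyn signs remain valid, and $Z'$ is the absolute value of a determinant. Expand this determinant in the deleted slit edges and apply Jacobi's complementary minor formula. This expresses $Z'/Z$ through $e^{O(n)}$ minors of $\cG$ of size $O(n)$, with coefficients $e^{O(n)}$. Each minor is indexed by the deleted vertices together with both ends of some slit edges. By Lemma \ref{lem:gauge},
\[
\log(Z'/Z)\le\sum_{\bb\text{ deleted}}\phi(\bb)-\sum_{\ww\text{ deleted}}\phi(\ww)+O(n\log n).
\]
The signed count of deleted vertices on a piece of the slit is the increment of $H'-H=-n(\e g-\delta)_++o(n)$ along it. So the right side equals $n^2\int(\e g-\delta)_+\,\rd\Phi+o(n^2)$.

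Compare this with \eqref{eq:low} and let $\delta\to0$. Then $m'=m-\mu\tau+O(\e)$ on $\{y<\e g/\mu\}$, and $m'=m$ elsewhere. Dividing by $\e$ and letting $\e\to0$ gives
\[
\int g\,\rd\Phi\ge\int g\,\frac{\sigma(m)-\sigma(m-\mu\tau)}\mu\,\rd s .
\]
As $\mu\downarrow0$, the quotient increases to $\inf_{B\in\partial\sigma(m)}B\cdot\tau$.
\end{proof}

\subsection{The gauge near the cusp}
In the rest of this section $(t,x)$ are $0$-coordinates. For $X$ near $0$, the function $S_X'$ has three zeros near $0$. In the liquid region put
\[
u_-(X)=u_+(X)=u(X)=\Re S_X(\zeta(X)),\qquad\text{so that}\qquad\nabla u=\Re L(\zeta(X)).
\]
If the zeros are real, say $a_1\le a_2\le a_3$, put $u_-=S_X(a_2)$ and $u_+=\min(S_X(a_1),S_X(a_3))$. The functions $u_\pm$ are continuous. They agree on the arctic curve, where we again call them $u$.

Let $\phi_-(X)$ and $\phi_+(X)$ be the smallest and largest limit points of $\phi(\vv)/n$ as $n\to\infty$ and $\vv/n\to X$. The function $\phi_-$ is lower semicontinuous. Add a constant to $\phi$ so that $\phi(\vv)/n\to u(X)$ for one liquid point $X$ near $0$ and one such sequence $\vv$.

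For small real $a$ let $A(a)$ be the arctic point where $S'_X(a)=S''_X(a)=0$. The tangent line there is $T_a=\{X:S_X'(a)=0\}$. Orient it by increasing $t$, and call its direction $\tau_a$. This is the inner normal of $O$ at $L(a)$, so
\begin{equation}\label{eq:supp}
\inf_{B\in O}B\cdot\tau_a=L(a)\cdot\tau_a .
\end{equation}
The direction $\tau_a$ is admissible at $m_0$. Indeed, let $d\ne0$ be an outer normal of $\cN$ at $m_0$. Then $\overline O+d\subset\overline O$, so \eqref{eq:supp} gives $d\cdot\tau_{a'}\ge0$ for all $a'$ near $a$. Hence $d\cdot\tau_a>0$.

In case (c), Lemma \ref{lem:lip} applied across the wall now rules out the value $\phi=-\infty$. So only black vertices lose edges, and $\phi=+\infty$ on missing vertices. It follows that $(\cG K)(\bb,\bb')=\one_{\bb=\bb'}$ for $\bb\in\GG_n$ and all $\bb'$ in $nU$, missing or not.

\begin{lem}\label{lem:near}
Near the cusp, $u_-\le\phi_-\le\phi_+\le u_+$.
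\end{lem}

\begin{proof}
In the liquid region, Lemma \ref{lem:slit} applied in both directions gives $\phi_\pm=u$. Near an arctic point $A(a)$ the tilt is close to $m_0$. So Lemma \ref{lem:lip} applies to an open cone of directions around $\tau_a$. Both the forward and the backward cone at $A(a)$ contain liquid points arbitrarily near $A(a)$. Hence $\phi_\pm=u$ on the arctic curve too.

Let $X$ be inside the facet. Along $T_a$ the number $S_X''(a)$ increases, and it vanishes at $A(a)$. So $X$ comes after $A(a_2)$ on $T_{a_2}$, and before $A(a_i)$ on $T_{a_i}$ for $i=1,3$. These three open segments lie in the facet. To see this, note that $S_X'(\zeta)/(\zeta-a)$ is concave in real $\zeta$ and increases along $T_a$, so it keeps two real zeros as $X$ moves forward. Apply Lemma \ref{lem:slit} and \eqref{eq:supp} inside each segment, and Lemma \ref{lem:lip} at its arctic end. This gives $\phi_-(X)\ge S_X(a_2)$ and $\phi_+(X)\le S_X(a_i)$ for $i=1,3$.
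\end{proof}

\subsection{The gauge along the axis}
The next lemma is the purpose of Assumption \ref{ass}.

\begin{lem}\label{lem:exit}
There is $q_*\in U$ with the following property. For every small complex $\eta$, with $a=\Re\eta$, there is a polygonal path from $A(a)$ to $q_*$ on which
\begin{equation}\label{eq:exit}
\phi_-(X)-\Re S_X(\eta)\ge u(A(a))-\Re S_{A(a)}(\eta).
\end{equation}
The path follows $T_a$ until it is near $q$, and then stays near $q$.
\end{lem}

\begin{proof}
As in the last proof, $\phi_-(X)\ge S_X(a)$ on $T_a$ from $A(a)$ onwards, up to and including the first point $X_a$ where $T_a$ leaves the facet. For small $a$ this does not happen before $T_a$ is near $q$. On $T_a$ we have $S_X(a)=O(a^2)$. Also, $S_X(a)-\Re S_X(\eta)$ increases with $t$, because $\ell_0(a)\ge\Re\ell_0(\eta)$. So \eqref{eq:exit} holds on this part of $T_a$.

We will choose $q_*$ with $\phi_-(q_*)>0$. Then \eqref{eq:exit} holds for small $\eta$ on a fixed ball around $q_*$, and it suffices to reach that ball. In case (c), take $q_*$ on the axis just beyond $q$.

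\emph{Case (a).} Take $q_*=q$, and suppose that $\phi_-(q)\le0$. Repeat the first part of the proof of Lemma \ref{lem:near} near $q$. Along a subsequence, at arctic points $X$ near $q$ we get
\[
\lim\phi/n=\phi_-(q)+B(q)\cdot(X-q)+o(|X-q|).
\]
We claim that, as $a\to0$ from a suitable side, $X_a\to q$ and the direction of $X_a-q$ tends to a vector $e$ with $B(q)\cdot e<0$. Since $|X_a-q|\ge c|a|$, this contradicts $\phi_-(X_a)\ge-Ca^2$.

If the arctic curve is transversal to the axis at $q$, then either of its unit tangent vectors can occur as $e$. These are normal to $\partial O$ at $B(q)$. Since $0\in\overline O\setminus\{B(q)\}$ and $O$ is strictly convex, $B(q)\cdot e\ne0$, and we choose the sign. Otherwise $q$ is a quadratic tangency with the axis, or a cusp entered along its own axis. Then for a suitable sign of $a$ the line $T_a$ meets the arctic curve shortly before $q$. So $e=-\tau_0$, and $B(q)\cdot\tau_0>0$ by strict convexity.

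\emph{Case (b).} Let $O_1$ be the hole of $m_1$, and let $e=m_1-m_0$. By continuity of $h$, the line between the facets is parallel to $e$. The direction $\tau_0$ is admissible, so it is not parallel to $e$. Monotonicity of $\partial\sigma$ then gives
\[
\inf_{B\in O_1}B\cdot e\ge\sup_{B\in O}B\cdot e>0 .
\]
Let $\tau''$ be admissible at $m_1$, so that $B\cdot\tau''$ is bounded below on $O_1$. For small $\delta>0$ the direction $\tau'=e+\delta\tau''$ is admissible at $m_1$, and $B\cdot\tau'\ge c>0$ on $O_1$. It crosses the line in the same sense as $\tau_a$, since $-\tau'$ and $-\tau_a$ point into $\cN$ from the same side.

Continue the path from $X_a$ in the direction $\tau'$. Lemma \ref{lem:lip} applies at the bend, with the level lines of $y$ being translates of the path along $e$. Lemma \ref{lem:slit} applies beyond it. So $\phi_-(X_a+s\tau')\ge S_{X_a}(a)+cs$ for small $s\ge0$. This preserves \eqref{eq:exit}, since $L(\eta)$ is small. Take $q_*=q+s\tau'$ with a small fixed $s>0$.
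\end{proof}

\section{The contour integral formula}\label{s:formula}

We prove Proposition \ref{prop:start}. Throughout this section $(t,x)$ are the coordinates of the chart $(0,0,r,nr^4)$. We write $\psi(\zeta)$, $\psi^*(\zeta)$, $G_\zeta$ for $\psi(r\zeta)$, $\psi^*(r\zeta)$, $G_{r\zeta}$. The notation $F\preceq F'$ means that for each $\e>0$ we have $|F|\le e^{\e N}F'$, once $r$ is small and then $n$ is large. As $r\to0$, the functions $r^{-4}u_\pm$ converge locally uniformly to the functions $U_\pm$ defined in the same way from $\Sigma_X$.

\subsection{Choice of paths}
For real $a,y$ we have
\begin{equation}\label{eq:vert}
\Re\Sigma_X(a+\ri y)=\Sigma_X(a)+(3a^2-t)y^2/2-y^4/4 .
\end{equation}
The maximum over $y$ is attained at $y^2=(3a^2-t)_+$. It equals
\begin{equation}\label{eq:M}
M_X(a)=\Sigma_X(a)+(3a^2-t)_+^2/4 .
\end{equation}
The function $M_X$ is $C^1$ and strictly convex. Its minimum is $U_-(X)$, attained at the real part of the non-real critical points of $\Sigma_X$, or else at the middle critical point. Fix a large constant $\Lambda$.

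\begin{lem}\label{lem:paths}
Let $\zeta=a+\ri y$ with $|\zeta|\le2$.
\begin{enumerate}
\item[(i)] There is a path $\alpha(\zeta)$ from $(-1,-\Lambda)$ to $(-1,\Lambda)$, within $|t|\le12$ and $|x|\le\Lambda$, on which $U_+(X)\le\Re\Sigma_X(\zeta)$.
\item[(ii)] Join $(3a^2,2a^3)$ to $(-\Lambda,0)$ along the lines $x=8a^3-2at$ and $t=-\Lambda$. On this path $U_-(X)\ge\Re\Sigma_X(\zeta)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $t_0=3a^2-y^2$, and follow the lines $x=-\Lambda$, $t=t_0$ and $x=\Lambda$. On $x=\pm\Lambda$ we have $U_+\le-c\Lambda^{4/3}$, while $\Sigma_X(\zeta)=O(\Lambda)$. On $t=t_0$ we have $\Re\Sigma_X(\zeta)=M_X(a)\ge U_-(X)$, which suffices outside the facet.

If $t_0=3k^2>0$, replace the part inside the facet by the two segments joining $(k^2,0)$ to $(3k^2,\pm2k^3)$. On these, $\pm k$ is an outer critical point, so $U_+(X)\le\Sigma_X(\pm k)$. The affine function $\Sigma_X(\pm k)-\Re\Sigma_X(\zeta)$ is non-positive at the arctic end. At $(k^2,0)$ it equals $\Re(\zeta^2-k^2)^2/4$. This is non-positive too, because $\zeta^2-k^2=2y(\ri a-y/3)$ and $y^2\le3a^2$.

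(ii) On the first line, $\Sigma_X$ has the critical points $a\pm\ri\sqrt{3a^2-t}$. So $U_-(X)=M_X(a)\ge\Re\Sigma_X(\zeta)$. On the second line $U_-\ge\Lambda^2/4-O(\Lambda)$, while $\Sigma_X(\zeta)=O(\Lambda)$.
\end{proof}

Let $\beta(\eta)$ run from $q_*$ backwards along the path of Lemma \ref{lem:exit} for $r\eta$, and then along the path (ii) for $\eta$. The two pieces are joined by a segment of length $O(r)$. The path crosses the rectangle $R=\{|t|\le13,\ |x|\le\Lambda+1\}$ once. In $R$ its coordinate $x$ has the sign of $\Re\eta$, up to an error $O(r)$.

Approximate all paths by dual paths with fixed end faces. Lemmas \ref{lem:near}, \ref{lem:exit} and \ref{lem:paths} give
\begin{equation}\label{eq:ab}
e^{\phi(\vv)-\vv\cdot L(r\zeta)}\preceq e^{-N\Re\zeta^4/4}\ \text{ along }\alpha(\zeta),\qquad e^{\vv\cdot L(r\eta)-\phi(\vv)}\preceq e^{N\Re\eta^4/4}\ \text{ along }\beta(\eta).
\end{equation}
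For fixed $\e$ and $r$ it is enough to use the paths of a finite net of points $\zeta,\eta$. So these bounds are uniform.

\subsection{The function $E$}
Let $\beta$ be one of the paths $\beta(\eta')$. On $R$ let $W_\beta$ be the indicator of the side of $\beta$ with larger $x$. Define on $R$
\[
f_\eta^+=\cG K_\beta\psi(\eta)-W_\beta\psi(\eta),\qquad f^-_\eta=f^+_\eta+\psi(\eta).
\]
By \eqref{eq:comm} and $\cG K=I$, these functions do not depend on $\beta$. On $R$ we have $K_\beta=KW_\beta-W_\beta K$, so $Kf_\eta^\pm=0$ there.

For a dual path $\gamma$ put $J_\gamma=\psi^*(\zeta)K_\gamma\psi(\eta)$. By \eqref{eq:comm} it depends only on the ends of $\gamma$. Translation by $e_1$ multiplies it by $e^{r(\zeta-\eta)}$. Hence
\[
J_{\ff\to\ff'}=\Omega(\ff)-\Omega(\ff'),\qquad\text{where}\qquad\Omega(\ff)=\frac{J_{\ff\to\ff+e_1}}{1-e^{r(\zeta-\eta)}} .
\]
The function $r(\zeta-\eta)\Omega(\ff)$ is holomorphic and bounded by $C|e^{\ff\cdot(L(r\eta)-L(r\zeta))}|$. By Lemma \ref{lem:green}(ii) it equals $1$ when $\zeta=\eta$.

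Let $\ff_-$ and $\ff_+$ be the first and last faces of the paths $\alpha$. Define
\begin{equation}\label{eq:F}
F(\zeta,\eta)=\Omega(\ff_+)-\psi^*(\zeta)K_\alpha f^+_\eta=\Omega(\ff_-)-\psi^*(\zeta)K_\alpha f^-_\eta ,
\end{equation}
which does not depend on $\alpha$, and put
\[
E(\zeta,\eta)=r(\zeta-\eta)F(\zeta,\eta)\,e^{N(\zeta^4-\eta^4)/4}.
\]
Then $E$ is real holomorphic and $E(\zeta,\zeta)=1$.

To bound $E$, take $\alpha=\alpha(\zeta)$ and $\beta=\beta(\eta)$. By Lemma \ref{lem:gauge} and \eqref{eq:ab},
\[
\psi^*(\zeta)K_\alpha\cG K_\beta\psi(\eta)\preceq e^{N\Re(\eta^4-\zeta^4)/4}.
\]
The rest of $F$ is $\Omega(\ff_+)+\psi^*K_\alpha W_\beta\psi$. This telescopes to a signed sum of $\Omega(\ff)$ over the faces of $\alpha$ where $W_\beta$ changes. Both bounds in \eqref{eq:ab} hold at such faces, and their product gives the same estimate for $r(\zeta-\eta)\Omega(\ff)$. Thus $E\preceq1$.

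\subsection{Inversion}
It remains to prove \eqref{eq:flat}. Let $\bb,\ww$ lie in the box, where $|U_\pm|\le1/100$. Split $\Gamma_1'$ into its right half $\Gamma^+$ and its left half $\Gamma^-$. Modify them within distance $O(1/n)$ of $0$, so that $\pm\Re\eta\ge1/n$ on $\Gamma^\pm$. This does not change the integral in \eqref{eq:flat}. Put $\eta_+=e^{\pi\ri/4}$ and $\eta_-=e^{3\pi\ri/4}$.

\emph{The variable $\eta$.} By \eqref{eq:comm}, the entries at $(\bb,\ww)$ of
\[
I_\pm=\cG K_\beta G_{\eta_\pm}-W_\beta G_{\eta_\pm}+\cG W_\beta
\]
do not depend on $\beta$. Lemma \ref{lem:green}(i) gives
\[
\sum_\pm\frac r{2\pi\ri}\int_{\Gamma^\pm}f_\eta^\pm(\bb)\psi^*_\ww(\eta)\,\rd\eta=(I_--I_++G_{\eta_-}-G)(\bb,\ww).
\]
Evaluate $I_\pm$ with $\beta=\beta(\eta_\pm)$. By \eqref{eq:GB}, \eqref{eq:ab} and $\eta_\pm^4=-1$, the first term is $O(e^{-N/5})$. On the box, $W_\beta=0$ for $\eta_+$ and $W_\beta=1$ for $\eta_-$. Therefore
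\begin{equation}\label{eq:inv1}
(\cG-G)(\bb,\ww)=\sum_\pm\frac r{2\pi\ri}\int_{\Gamma^\pm}f_\eta^\pm(\bb)\psi^*_\ww(\eta)\,\rd\eta+O(e^{-N/5}).
\end{equation}

\emph{The variable $\zeta$.} Let $\eta\in\Gamma^+$ and $f=f^+_\eta$. Let $\gamma$ be a periodic dual path from $\ff_+$ to infinity in the direction $e_1$. For imaginary $\zeta$ the series $J_\gamma$ converges to $\Omega(\ff_+)$. Let $\alpha_1$ be the path from $\ff_-$ to $\ff_+$ along $t=-1$. Let $\alpha_2$ follow the other three sides of $[-1,1]\times[-\Lambda,\Lambda]$. By \eqref{eq:comm}, $G(K_{\alpha_1}-K_{\alpha_2})f=f$ on the box. So \eqref{eq:F} and Lemma \ref{lem:green}(i) give, on the box,
\begin{equation}\label{eq:inv2}
\frac r{2\pi\ri}\int_{\Gamma_1}\psi(\zeta)F(\zeta,\eta)\,\rd\zeta=f-G_\ri K_{\alpha_1}f+GK_{\alpha_2}f+(G_\ri-G)K_\gamma\psi(\eta).
\end{equation}

We bound the last three terms, computing $f$ with $\beta=\beta(\eta)$. Up to negligible errors, $\Re\eta^2=0$ and $\Re\eta^4\le0$, and $x\ge0$ where $W_\beta=1$. Hence $\psi(\eta)\preceq1$ on the support of $W_\beta$, and $f\preceq1+e^{NU_+}$. The sum of $|\psi(\eta)|$ along $\gamma$ is also $\preceq1$. Now use \eqref{eq:GB}.
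\begin{itemize}
\item On $t=-1$ we have $U_+\le M_X(0)=1/4$ and $G_\ri(\bb,\cdot)\preceq e^{-0.49N}$.
\item On the sides $x=\pm\Lambda$ of $\alpha_2$ we have $U_+\le0$. There and on $\gamma$, the choice $B=L(\mp r)$ gives $G(\bb,\cdot)\preceq e^{-N}$.
\item On the side $t=1$ we have $U_+\le C$. A fixed $B=(0,\delta)\in O$ gives $|G(\bb,\cdot)|\le Ce^{-cN/r^2}$.
\end{itemize}
So the right side of \eqref{eq:inv2} is $f+O(e^{-N/5})$. For $\eta\in\Gamma^-$ the same argument applies to $f_\eta^-$, using the second expression in \eqref{eq:F} and a path from $\ff_-$ in the direction $-e_1$.

Insert these formulas in \eqref{eq:inv1}. Since $\psi_\ww^*(\eta)\preceq e^{N/50}$, we obtain \eqref{eq:flat}. This proves Proposition \ref{prop:start}.\qed

\section{Improvement of flatness}\label{s:flat}

We prove Proposition \ref{prop:improve} by compactness. Consider a sequence of $\lambda$-flat charts with $\lambda=\e N$ and
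\[
\e,r,a\to0,\qquad\log(N/r)=o(\lambda).
\]
It suffices to prove the conclusion along a subsequence, with $\theta$ and the implied constants independent of the sequence.

We use the compactness theorem for plurisubharmonic functions and Hartogs' lemma \cite[Sections 3.2 and 4.1]{Hor}, in the following form. Let $v_n$ be plurisubharmonic and uniformly bounded above on a domain. Unless $v_n\to-\infty$ locally uniformly, a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic $v$. Then $\limsup v_n(Z_n)\le v(Z)$ whenever $Z_n\to Z$, and $v_n(Z_n)\to v(Z)$ for some $Z_n\to Z$.

Since $E(0,0)=1$, we may assume that $\lambda^{-1}\log|E|\to v$. Here $v\le1$, $v(0,0)\ge0$ and $v(\bar\zeta,\bar\eta)=v(\zeta,\eta)$.

\subsection{A cycle inequality}

\begin{lem}\label{lem:cycle}
There is an absolute constant $\rho>0$ such that
\[
v(\zeta_1,\bar\zeta_2)+v(\zeta_2,\bar\zeta_3)+v(\zeta_3,\bar\zeta_1)\le0
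\]
whenever $|\zeta_i|<\rho$ and the six points $\zeta_i,\bar\zeta_i$ are distinct.
\end{lem}

\begin{proof}
We may assume that the three terms are finite. Let $X_i=(t_i,x_i)$ be the real point with $\Sigma_{X_i}'(\zeta_i)=0$. For small $\rho$ it lies well inside the box. Choose a row of marked edges whose time coordinate tends to $t_i$. Their space coordinates $y_i$ form a progression of step $r/N$.

For complex $y_i$ near $x_i$, the function $\widetilde\Sigma$ of this row has critical points near $\zeta_i^+=\zeta_i$ and $\zeta_i^-=\bar\zeta_i$. Denote the critical values by $V_i^\pm(y_i)$. They are holomorphic in $y_i$, and conjugate to each other for real $y_i$. The bounded offset between the two ends of a marked edge is absorbed in $\chi\chi^*$, which is bounded away from $0$.

\emph{Step 1: saddle points.} Consider \eqref{eq:flat} with $\bb$ in row $i$ and $\ww$ in row $j\ne i$. Move $\Gamma_1$ to the vertical line through $\zeta_i$. Move the upper half of $\Gamma_1'$ to the graph $\Im\eta=(3(\Re\eta)^2-t_j)_+^{1/2}$, and the lower half to its mirror image. Keep the endpoints fixed by adding horizontal segments at $\pm\ri$ and arcs of the unit circle. On the added pieces $\Re\Sigma_{X_i}\le-1/10$ and $\Re\Sigma_{X_j}\ge1/10$, respectively.

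By \eqref{eq:vert} and \eqref{eq:M}, the function $\Re\Sigma_{X_i}$ is maximal on its contour exactly at $\zeta_i^\pm$, and $\Re\Sigma_{X_j}$ is minimal on its contour exactly at $\zeta_j^\pm$. These extrema are non-degenerate. The upper halves of the contours cross at one point $\xi$. Since $E(\zeta,\zeta)=1$, Lemma \ref{lem:green}(i) shows that the residue at $\zeta=\eta$ turns $G$ into $G_{a+r\xi}$. By \eqref{eq:GB}, this term is bounded by a constant times the exponential factor of the integrand at $\zeta=\eta=\xi$.

Thus, for lattice points $y_i,y_j$ near $x_i,x_j$,
\begin{equation}\label{eq:saddle}
\cG^a(\bb,\ww)=\sum_{\iota,\iota'=\pm}e^{N(V_i^\iota(y_i)-V_j^{\iota'}(y_j))}A_{ij}^{\iota\iota'}(y_i,y_j)+O\big(e^{N\Re(V_i^+(y_i)-V_j^+(y_j))-cN}\big).
\end{equation}
Each summand is the integral over two fixed short arcs through $\zeta_i^\iota$ and $\zeta_j^{\iota'}$. So $A_{ij}^{\iota\iota'}$ is holomorphic on a fixed complex neighbourhood of $(x_i,x_j)$. Moving the arcs through the displaced critical points gives $|A_{ij}^{\iota\iota'}|\le Ce^\lambda$ there. Write $A_{ij}=A_{ij}^{+-}$.

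\emph{Step 2: a lower bound.} We find complex $(y_i,y_j)\to(x_i,x_j)$ with
\begin{equation}\label{eq:Alow}
\liminf\lambda^{-1}\log|A_{ij}(y_i,y_j)|\ge v(\zeta_i,\bar\zeta_j).
\end{equation}
Write $Z=(\zeta,\eta)$ and $\mathcal E(Z)=\chi\chi^*E/(\zeta-\eta)$. Choose $Z_0\to(\zeta_i,\bar\zeta_j)$ with $\lambda^{-1}\log|\mathcal E(Z_0)|\to v(\zeta_i,\bar\zeta_j)$. Put $\mu=\sqrt{\lambda N}$, so that $\lambda\ll\mu\ll N$. Let $Z_1$ maximize $|\mathcal E(Z)|e^{-\mu|Z-Z_0|^2}$ on a fixed small polydisc containing the arcs. Then $Z_1-Z_0\to0$ and $|\mathcal E(Z_1)|\ge|\mathcal E(Z_0)|$. With $k=2\mu\,\overline{(Z_1-Z_0)}$ we also have
\begin{equation}\label{eq:touch}
\big|\mathcal E(Z_1+Z)e^{-k\cdot Z}/\mathcal E(Z_1)\big|\le e^{\mu|Z|^2},\qquad|k|^2=o(\lambda N).
\end{equation}
The quotient in \eqref{eq:touch} equals $1$ at $Z=0$. By Montel's theorem and the maximum principle, it tends to $1$ on the scale $|Z|=O(N^{-1/2})$.

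Choose $y_i,y_j$ so that $Z_1$ is a critical point of $N(\widetilde\Sigma_\bb(\zeta)-\widetilde\Sigma_\ww(\eta))+k\cdot Z$. This is possible because $y_i,y_j$ are the coefficients of the linear terms. Move the arcs through $Z_1$. By \eqref{eq:touch} and dominated convergence, the integral is comparable to $rN^{-1}$ times the modulus of the integrand at $Z_1$. The point $Z_1$ is within $O(|k|/N)$ of the critical point of the original phase. So the exponent at $Z_1$ differs from $N(V_i^+-V_j^-)$ by $O(|k|^2/N)=o(\lambda)$. This proves \eqref{eq:Alow}.

\emph{Step 3: an upper bound for the product.} We show that
\begin{equation}\label{eq:Aup}
|A_{12}A_{23}A_{31}(y)|\le e^{o(\lambda)}\quad\text{uniformly for real $y$ near }(x_1,x_2,x_3).
\end{equation}
For any three edges, Lemma \ref{lem:gauge} gives $|\cG^a(\bb_1,\ww_2)\cG^a(\bb_2,\ww_3)\cG^a(\bb_3,\ww_1)|\le C$. Fix a real point $y^0$, put $s=N(y-y^0)$, and multiply out \eqref{eq:saddle}. We find that
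\[
\Pi(s)=\sum_{\nu\in\{-1,0,1\}^3}e^{-\ri\sum_i\nu_i\omega_is_i}\Psi_\nu(s)
\]
is bounded on a translate of $r\Z^3$, for $|s|\le cN$. Here the real number $\omega_i$ is close to $2\Im\zeta_i\neq0$. The functions $\Psi_\nu$ are holomorphic and satisfy
\[
|\Psi_\nu(s)|\le Ce^{3\lambda+C|s|^2/N},\qquad|\Psi_{111}(0)|=|A_{12}A_{23}A_{31}(y^0)| .
\]

Fix $\delta\in(0,1)$ and let $p=\lceil\delta\lambda\rceil$. For $|s|\le\mu$ we have $|\Psi_\nu|\le e^{C\lambda}$. Replace each $\Psi_\nu$ by its Taylor polynomial of degree less than $p$. For $|s|\le Cp$ the error is at most $e^{C\lambda}(C\sqrt\e)^p=o(1)$.

We extract $\Psi_{111}(0)$ one variable at a time. Take lattice points $s^0+jd$ with $0\le j<3p$, where $|s^0|\le r$ and $d\in[1,2]$. The three points $e^{-\ri\nu\omega d}$, $\nu\in\{-1,0,1\}$, are separated. Let $\sum_{j<3p}c_jz^j$ be the Hermite interpolant that agrees with $z^{-s^0/d}$ to order $p$ at $e^{-\ri\omega d}$, and vanishes to order $p$ at the other two points. Hermite's integral formula gives $\sum|c_j|\le C^p$, with $C$ independent of $\delta$.

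The functional $f\mapsto\sum_jc_jf(s^0+jd)$ sends $e^{-\ri\xi s}$ to $1+O((\xi-\omega)^p)$ near $\xi=\omega$. The result vanishes to order $p$ at $\xi=0$ and at $\xi=-\omega$. Differentiate in $\xi$. For a polynomial $\Psi$ of degree less than $p$, the functional therefore sends $e^{-\ri\nu\omega s}\Psi(s)$ to $\one_{\nu=1}\Psi(0)$. Applying it in all three variables gives $|\Psi_{111}(0)|\le e^{C\delta\lambda}$. Since $\delta$ is arbitrary, \eqref{eq:Aup} follows.

\emph{Step 4: conclusion.} By \eqref{eq:Alow} we may assume that $\lambda^{-1}\log|A_{ij}|\to v_{ij}$ in $L^1_{\rm loc}$, with $v_{ij}(x_i,x_j)\ge v(\zeta_i,\bar\zeta_j)$. By \eqref{eq:Aup} and the two-constants theorem in each variable, $v_{12}+v_{23}+v_{31}\le C|\Im y|$ near $(x_1,x_2,x_3)$. This holds almost everywhere, and hence everywhere by the sub-mean value property. Evaluate it at $(x_1,x_2,x_3)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:improve}}
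The sum in Lemma \ref{lem:cycle} is subharmonic on the polydisc $|\zeta_i|<\rho$. It is non-positive almost everywhere and non-negative at the origin. So it vanishes identically.

Taking $\zeta_2=\zeta_3=0$ gives $v(\zeta,0)=-v(0,\bar\zeta)$. Hence $v(\zeta,0)$ is harmonic and bounded by $1$ in absolute value. It is also invariant under conjugation, so it equals $\Re g(\zeta)$ for a real holomorphic $g$ with $g(0)=0$. Taking $\zeta_3=0$ then gives $v(\zeta,\eta)=\Re(g(\zeta)-g(\eta))$. For $|\zeta|,|\eta|\le\rho/2$ we have $|g|\le C$ with an absolute constant, and Hartogs' lemma gives
\begin{equation}\label{eq:split}
|E(\zeta,\eta)|\le\exp\big(\lambda\Re(g(\zeta)-g(\eta))+o(\lambda)\big).
\end{equation}

By the implicit function theorem, there are a real $\zeta_*=O(\e)$ and a point $Y'$ with chart coordinates $O(\e)$ such that the first three derivatives of $\Phi=\widetilde\Sigma_{Y'}+\e g$ vanish at $\zeta_*$. For $\theta<\rho/10$ and $|\zeta|\le2$,
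\[
N\big(\Phi(\zeta_*+\theta\zeta)-\Phi(\zeta_*)\big)=-N'\zeta^4/4+O(\theta^5\lambda),\qquad N'=\theta^4N(1+O(\e)).
\]
Put $a'=a+r\zeta_*$. With $\hat\zeta=\zeta_*+\theta\zeta$ and $\hat\eta=\zeta_*+\theta\eta$, define
\[
E'(\zeta,\eta)=E(\hat\zeta,\hat\eta)\exp\Big(N\big(\widetilde\Sigma_{Y'}(\hat\zeta)-\widetilde\Sigma_{Y'}(\hat\eta)\big)+N'(\zeta^4-\eta^4)/4\Big).
\]
This function is real and equals $1$ on the diagonal. By \eqref{eq:split}, $\log|E'|\le C\theta^5\lambda+o(\lambda)$. For a small absolute constant $\theta$, this is less than $\theta^{1/2}\e N'$.

It remains to check \eqref{eq:flat} for the chart $(Y',a',\theta r,N')$. Its box has old coordinates $|t|\le\theta^2/100+O(\e)$ and $|x|\le\theta^3/100+O(\e)$. In the old formula, translate both contours by $\zeta_*$, keeping their endpoints. They still cross on the real line, so no residue appears. Discard the parts at distance more than $\theta$ from $\zeta_*$. This costs at most $e^{-\theta^4N/5+o(N)}$. Changing the gauge from $a$ to $a'$ multiplies all errors by $e^{O(\e N)}$. After the substitution $\hat\zeta,\hat\eta$, what remains is exactly the integral in \eqref{eq:flat} for the new chart and $E'$. The total error is less than $e^{-N'/100}$.\qed

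\section{Rigidity of the Pearcey kernel}\label{s:rigid}

We prove Proposition \ref{prop:rigid} by testing \eqref{eq:var} on the interval $I=[s^3,2s^3]$ as $s\to\infty$. By approximation, \eqref{eq:var} holds for all bounded measurable $g$ supported on $I$. Suppose that $Q=\delta+(z-w)A$, where the polynomial $A\ne0$ has degree $d-1\ge0$ and top homogeneous part $A_0$.

\subsection{Asymptotics}
Let $\langle A\rangle(y,x)$ denote the integral \eqref{eq:DQ} at time $0$ with $Q/(z-w)$ replaced by $A$. Then $D_Q=\delta D_1+\langle A\rangle$. Split $\Gamma'$ into its upper and lower halves. Split $\Gamma$ into a contour from $+\infty$ to $\ri\infty$ and one from $-\ri\infty$ to $+\infty$. Accordingly $\langle A\rangle=\sum_{\iota,\iota'=\pm}\langle A\rangle_{\iota\iota'}$.

The relevant saddle points are $z_\pm(x)=x^{1/3}e^{\pm\pi\ri/3}$. The critical values are $-\frac38x^{4/3}\mp\ri\vartheta(x)$, where $\vartheta(x)=\frac{3\sqrt3}8x^{4/3}$. From now on we multiply all kernels by $\exp(\frac38(y^{4/3}-x^{4/3}))$, which does not affect \eqref{eq:var}. The saddle point method gives
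\begin{equation}\label{eq:wkb}
\langle A\rangle_{\iota\iota'}(y,x)=c_{\iota\iota'}\frac{e^{\ri\iota'\vartheta(x)-\ri\iota\vartheta(y)}}{(xy)^{1/3}}\Big(A_0\big(z_\iota(y),z_{\iota'}(x)\big)+O(s^{d-2})\Big),
\end{equation}
with all $c_{\iota\iota'}\ne0$ and $3e^{\pm2\pi\ri/3}c_{\pm\pm}=\pm1/(2\pi\ri)$. This holds for any polynomial $A$, uniformly for $x,y$ in a complex neighbourhood of $I$ of width $cs^3$.

Integration by parts gives $(x-y)D_1(y,x)=\langle z^2+zw+w^2\rangle(y,x)$. It also shows that each of the four parts of the right side is constant on the diagonal $x=y$. By \eqref{eq:wkb}, the constant is $\iota/(2\pi\ri)$ if $\iota=\iota'$, and $0$ otherwise. After removing the oscillating factor, each part has derivatives $O(s^{-3})$, by Cauchy's estimate. Hence on $I\times I$,
\begin{equation}\label{eq:sine}
D_1(y,x)=\frac{\sin(\vartheta(x)-\vartheta(y))}{\pi(x-y)}+O(s^{-3}).
\end{equation}

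Let $|g|\le1$ be supported on $I$, and put
\[
V(g)=\int g(x)^2D_1(x,x)\,\rd x-\iint g(x)g(y)D_1(x,y)D_1(y,x)\,\rd x\,\rd y .
\]
By \eqref{eq:sine}, $|D_1|\le C\min(s,|x-y|^{-1})$, so $V(g)=O(s^4)$. In \eqref{eq:sine} we may replace $1/(x-y)$ by $\sqrt{\vartheta'(x)\vartheta'(y)}/(\vartheta(x)-\vartheta(y))$ without changing the error. The main term is then the sine kernel in the variable $\vartheta$, whose number variance is logarithmic. The error term contributes $O(\log s)$. So $V(\one_I)=O(\log s)$.

Since $\langle A\rangle=O(s^{d-3})$, the inequality \eqref{eq:var} now gives
\begin{equation}\label{eq:key}
\iint g(x)g(y)\langle A\rangle(x,y)\langle A\rangle(y,x)\,\rd x\,\rd y\le\delta V(g)+O(s^d\log s).
\end{equation}

\subsection{The case $d\ge3$}
Let $\mathcal X=[1,2]\times\R/2\pi\Z$, and write $\hat x=(x/s^3,\vartheta(x))\in\mathcal X$. By \eqref{eq:wkb},
\[
\langle A\rangle(y,x)=s^{d-3}\big(k(\hat y,\hat x)+o(1)\big)
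\]
for a real-valued analytic function $k$ on $\mathcal X^2$. It is not identically zero, since $A_0\ne0$ and the four oscillating factors are linearly independent.

Take $g(x)=g_0(\hat x)$ with $g_0$ continuous, and divide \eqref{eq:key} by $s^{2d}\gg s^4$. The points $\hat x$ equidistribute in $\mathcal X$. So the symmetric kernel $k(p,p')k(p',p)$ is negative semidefinite. Its diagonal $k(p,p)^2$ is non-negative, so the kernel vanishes identically. By analyticity $k\equiv0$, a contradiction.

\subsection{The case $d\le2$}
Take $g=\one_I$. The right side of \eqref{eq:key} is $o(s^{2d})$. Write $A=\sum A_{jk}z^jw^k$. Each $\langle z^jw^k\rangle(y,x)$ is a function of $(j,y)$ times a function of $(k,x)$. So the left side of \eqref{eq:key} equals
\[
\sum A_{jk}A_{j'k'}\,m_{jk'}\,m_{j'k},\qquad m_{jk}=\int_I\langle z^jw^k\rangle(x,x)\,\rd x .
\]
The oscillating terms of \eqref{eq:wkb} do not contribute to $m_{jk}$ at leading order. The others give $m_{jk}=(\mu_{j+k}+o(1))s^{j+k+1}$, where
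\[
\mu_l=-\frac{2^{(l+1)/3}-1}{\pi(l+1)}\sin\frac{(l+1)\pi}3 .
\]
Thus $\mu_0\neq0$, $\mu_1\ne0$ and $\mu_2=0$. For $d=1$ the left side of \eqref{eq:key} is $(A_{00}^2\mu_0^2+o(1))s^2$. For $d=2$ it is $((A_{10}^2+A_{01}^2)\mu_1^2+o(1))s^4$. In both cases it is at least $cs^{2d}$, a contradiction.

Hence $A=0$. This proves Proposition \ref{prop:rigid}, and completes the proof of Theorem \ref{thm:main}.\qed

\end{document}
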